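\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\bf\Large Crossing Estimates without Symmetry\\[1ex] in Two-Dimensional Dependent Bond Percolation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Russo--Seymour--Welsh problem for translation-invariant, positively associated bond percolation on the square lattice, with no further symmetry and no mixing assumption.
First, if rectangles of some fixed aspect ratio are crossed the short way with probability bounded below, uniformly in size and orientation, then rectangles of every aspect ratio are also crossed the long way with probability bounded below.
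Second, we prove a quantitative version which allows anisotropic scaling. It shows that a Russo--Seymour--Welsh inequality holds at all scales exactly when the crossing probabilities in different directions are comparable.
Third, the assumption on smaller scales cannot be dropped. The one-scale theorem of K\"ohler-Schindler and Tassion fails without lattice symmetries, even if short crossings in all directions have probability close to one.
\end{abstract}

\section{Introduction}

Let every edge of the square lattice $\Z^2$ be open or closed at random.
A rectangle, in any position and orientation, is crossed between two opposite sides if it contains a curve that joins them and runs along open edges.
Write $H(a,b)$ for the infimum, over all rectangles with side lengths $a$ and $b$, of the probability of a crossing between the two sides at distance $a$.
For $\lambda>1$, the numbers $H(n,\lambda n)$ and $H(\lambda n,n)$ measure short and long crossings, respectively.
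Much of planar percolation theory rests on the answer to the question ``When does a lower bound for short crossings give a lower bound for long ones?''

Russo \cite{R} and Seymour and Welsh \cite{SW} answered it for independent percolation.
Bollob\'as and Riordan \cite{BR1} and Tassion \cite{T} developed arguments for dependent models.
The most general result so far is due to K\"ohler-Schindler and Tassion \cite{KT}. It needs only symmetry and the following property.

\begin{defi}
A probability measure $\pr$ on configurations is positively associated if $\pr(A\cap B)\ge\pr(A)\pr(B)$ whenever the events $A$ and $B$ are increasing, that is, preserved by opening edges.
\end{defi}

Their theorem concerns positively associated measures that are invariant under all symmetries of $\Z^2$.
It bounds the probability of crossing an axis-parallel rectangle the long way from below by a function of the probability of crossing it the short way. This function is a homeomorphism of $[0,1]$ which depends only on the aspect ratio.
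Recent applications such as \cite{Ba,Ry} inherit the symmetry assumption.
As noted in \cite[Comment 5]{KT}, this assumption cannot simply be deleted: a fixed family of parallel diagonal lines crosses axis-parallel rectangles the short way, but never the long way.
That example is degenerate, because nothing crosses transversally to the lines.
It leaves open whether symmetry is needed for anything beyond excluding such a degeneracy.
Crossing estimates with little symmetry were obtained in \cite{BR2,DTT}, but these use independence.

For the non-coexistence of infinite clusters, the corresponding question has been answered.
The reflections used by Gandolfi, Keane and Russo \cite{GKR} were removed by Sheffield \cite{S} and by Carstens \cite{C}; see also \cite{DRT}.
Carstens fixes a finite set $\Delta$ and obtains two paths in different positions relative to $\Delta$ by translation, where earlier proofs reflect or rotate.
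Positive association combines them into a barrier for paths of the opposite type.
A similar barrier appears, at finite scales, in the proof of our first result.

\begin{thm}\label{box}
Let $\pr$ be a probability measure with the following properties:
\begin{itemize}
\item[i)] $\pr$ is invariant under the translations of $\Z^2$;
\item[ii)] $\pr$ is positively associated;
\item[iii)] $\liminf_{n\to\infty}H(n,\lambda n)>0$ for some $\lambda\ge1$.
\end{itemize}
Then $\liminf_{n\to\infty}H(\lambda' n,n)>0$ for every $\lambda'\ge1$.
\end{thm}

Theorem \ref{box} is a special case of a quantitative statement, in which the shape of the relevant boxes may change with the scale.
Let $B(r)$ be the closed disc of radius $r$ around the origin.
Let $w_A(u)$ be the width of a compact set $A$ in the direction of the unit vector $u$.

\begin{defi}
Let $\rho\ge5$. A $\rho$-gauge is a sequence $(E_k)_{k\ge0}$ of filled ellipses centred at the origin such that $E_0=B(1)$ and $2E_k\subset E_{k+1}\subset\rho E_k$. We call $k$ the level and put
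\begin{align*}
a_k&:=\pr(\text{an open path meets both $E_k$ and the complement of $\rho E_k$}),\\
e_k&:=\inf_u\pr(\text{$\rho E_k$ contains an open path $\gamma$ with $w_\gamma(u)\ge w_{E_k}(u)$}),\\
c_k&:=\pr(\text{$\rho E_k$ contains an open circuit surrounding $E_k$}).
\end{align*}
\end{defi}

Thus $a_k$ refers to a short crossing in some direction, $e_k$ to short crossings in the worst direction, and $c_k$ to long crossings.
Call $\varphi:[0,1]\to[0,1]$ a modulus if it is non-decreasing and vanishes only at $0$.

\begin{thm}\label{gauge}
For every $\rho\ge5$ and every modulus $\varphi$ there is a modulus $\psi$ with the following property.
If $\pr$ satisfies i) and ii), $(E_k)$ is a $\rho$-gauge, and $e_k\ge\varphi(a_k)$ for all $k\le n$, then
$$c_n\ge\psi(a_n)\,.$$
\end{thm}

Since $e_k\ge c_k$, the hypothesis is also necessary.

\begin{cor}
Fix a gauge and a measure satisfying i) and ii).
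There is a modulus $\psi$ with $c_k\ge\psi(a_k)$ for all $k$ if and only if there is a modulus $\varphi$ with $e_k\ge\varphi(a_k)$ for all $k$.
\end{cor}

Suppose that $\pr$ has all symmetries of $\Z^2$ and $E_k=B(2^k)$.
A path of diameter at least $3\cdot2^k$ has width at least $2^{k+1}$ in one of any two orthogonal directions, so $e_k\ge a_k/2$.
Theorem \ref{gauge} then gives the lower bound of \cite{KT} in annulus form.
From \cite{KT} we borrow the plan of showing, by induction over the scales, that long paths reach a fixed small set.
The inductive step in \cite{KT} uses the lattice symmetries. Ours is an argument about the convex hulls of paths.

The symmetric theorem involves one scale only, whereas Theorem \ref{gauge} makes an assumption on all smaller scales.
Our third result shows that this difference is real.
We say that $\pr$ has bounded energy if the conditional probability that an edge is open, given all other edges, is bounded away from $0$ and $1$.

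\begin{thm}\label{counter}
For every $\eps>0$ there are arbitrarily large $n$ for which some measure $\pr$ has all of the following properties:
\begin{itemize}
\item[a)] $\pr$ is translation-invariant, positively associated and has bounded energy;
\item[b)] with probability at least $1-\eps$, the disc $B(90n)$ contains an open path whose width is at least $n$ in every direction;
\item[c)] with probability at least $1-\eps$, no open path in $B(90n)$ joins $\{x\le0\}$ to $\{x\ge60n\}$.
\end{itemize}
\end{thm}

For each direction, the path in b) crosses one of $360$ fixed rectangles of size $n/2\times180n$ the short way.
Positive association and translation invariance therefore give $H(n/3,200n)\ge1-\eps^{1/360}$, while c) gives $H(200n,n/3)\le\eps$.
Hence there is no modulus $\psi$ such that $H(600n,n)\ge\psi(H(n,600n))$ for all large $n$ and all measures satisfying i) and ii).

So symmetry can be replaced by non-degeneracy if all scales are considered together, but not at a single scale.
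Note that the measure in Theorem \ref{counter} depends on $n$.
Note also that condition iii) has to be verified separately for any particular model; we do not address this here.

\section{Notation}

A path is a finite sequence of neighbouring vertices, possibly a single one, and is identified with the corresponding polygon.
It is open if all its edges are open.
A dual path is a path of the lattice $\Z^2+(\frac12,\frac12)$ that crosses only closed edges.
An open path and a dual path are always disjoint.
We use the standard facts on planar duality from \cite[Section 11.2]{G}.
Given a gauge, we put
$$b_k:=\pr(\text{no dual path meets both $E_k$ and the complement of $\rho E_k$})\,.$$
Clearly $b_k\ge c_k$.

The support function of a non-empty compact set $A\subset\R^2$ is $h_A(u):=\max_{z\in A}z\cdot u$.
It depends only on the convex hull of $A$, and $w_A(u)=h_A(u)+h_A(-u)$.

\begin{defi}
Two compact sets $A$ and $A'$
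\begin{itemize}
\item are $\eps$-close if $|h_A-h_{A'}|\le\eps$ on the unit circle;
\item interlace with margin $s>0$ if there are four unit vectors, in cyclic order, at which $h_A-h_{A'}$ is alternately $\ge s$ and $\le-s$.
\end{itemize}
\end{defi}

Replacing one of the two sets by an $\eps$-close set reduces the margin by at most $\eps$.
Finally, $i$ always denotes the least integer with $2^i\ge4\rho$.

\section{Short crossings in all directions force long crossings}

Throughout this section $\pr$ satisfies i) and ii), and a $\rho$-gauge is fixed.
We prove Theorem \ref{gauge} by contradiction.
Assuming that $a_n$ is not small but $c_n$ is tiny, we show that $a_m$ is not small and $b_m$ is small at all lower levels $m$.
At the scale of the lattice this is impossible.

To treat level $m$, we fix $\Delta:=E_m$ and show that large paths of both types visit $\Delta$.
We move from one scale to a larger one in three steps.
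First, dual paths are almost certain, and they have a typical shape which is wide in every direction.
Second, two open paths through $\Delta$ whose shapes are translates of each other form a barrier with a gap at $\Delta$. This forces much larger dual paths through $\Delta$.
Third, these dual paths force large open paths through $\Delta$.
The lower bound obtained in the third step does not deteriorate, so the procedure can be repeated any number of times.

We begin with the topological input, whose role resembles that of the winding numbers in \cite{C}.

\begin{lem}[Gate lemma]\label{gate}
\begin{itemize}
\item[a)] Two path-connected compact sets that interlace intersect.
\item[b)] If $w_A(u)\ge w_{A'}(u)+2s$ and $w_A(u')\le w_{A'}(u')-2s$ with $s>0$, then some translate of $A$ interlaces $A'$ with margin $s$.
\item[c)] Let two open paths meet a convex set $\Delta$. Then every dual path that interlaces their union meets $\Delta$. The same holds with the two types exchanged.
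\end{itemize}
\end{lem}

\pf
a) Let $u_1,\dots,u_4$ be the four directions, with $h_A>h_{A'}$ at $u_1$ and $u_3$.
Choose $z_r\in A\cup A'$ maximizing $z\cdot u_r$.
Then $z_1,z_3\in A\setminus A'$ and $z_2,z_4\in A'\setminus A$, and all four points lie on the boundary of the convex hull $C$ of $A\cup A'$.
Note that $C$ has positive width in each direction $u_r$, since $h_A(u_r)\ne h_{A'}(u_r)$.

If $z_1=z_3$, then $u_3\neq-u_1$, and the normal cone of $C$ at $z_1$ contains $u_2$ or $u_4$. This is impossible because $z_1\in A$.
Likewise $z_2\ne z_4$.
So the four points are distinct, and $C$ is not a segment, since otherwise each of them would be an endpoint.
They appear on $\partial C$ in the cyclic order of their normals.
Hence a curve from $z_1$ to $z_3$ in $A$ meets any curve from $z_2$ to $z_4$ in $A'$.

b) The vectors $u$ and $u'$ are linearly independent.
Choose $y$ such that $h_{A+y}-h_{A'}$ takes equal values at $\pm u$, and equal values at $\pm u'$.
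These values are $\ge s$ and $\le-s$, respectively.

c) Join the two open paths by a segment in $\Delta$. This does not change the convex hull of their union.
By a), the dual path meets the resulting set, and it can only do so on the segment.
\eop

Applied to convex hulls, part a) shows that the hulls of interlacing sets always intersect.
The next lemma collects two routine estimates.

\begin{lem}\label{levels}
For every $J$ there is a constant $M=M(\rho,J)$ such that
\begin{itemize}
\item[a)] $a_k\ge a_l/M$, $a_k\ge e_l/M$ and $c_l\ge b_k^M$ whenever $k+i\le l\le k+J$;
\item[b)] $c_k\ge(e_k/M)^M$ whenever $k\le J$.
\end{itemize}
\end{lem}

\pf
a) Since $E_k\supset B(1)$, every translate of $E_k/4$ lies in a lattice translate of $E_k$.
So $\rho E_l$ is covered by a bounded number of sets $z+E_k$ with $z\in\Z^2$.
If such a set meets $2E_l$, then $z+\rho E_k\subset\frac{13}4E_l$, because $\rho E_k\subset E_l/4$.
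Hence a path from $E_l$ to the complement of $\rho E_l$ joins some $z+E_k$ to the complement of $z+\rho E_k$.
So does a path counted by $e_l$, which is too wide to fit into a translate of $\rho E_k$.
Union bounds give the first two inequalities.

With probability at least $b_k^M$, no dual path joins any of the sets $z+E_k$ to the complement of $z+\rho E_k$.
The centres of the faces meeting $E_l$ lie in $2E_l$, so their dual clusters then stay in $\frac{13}4E_l$.
The outer boundary of the union of the faces in these clusters is an open circuit in $5E_l$ surrounding $E_l$.

b) The set $\rho E_k\subset B(\rho^{J+1})$ contains a bounded number of edges.
With probability at least $e_k$ one of the horizontal ones is open, and the same is true for the vertical ones.
By i), each edge is open with probability at least $e_k/M$.
By ii), all edges in $\rho E_k$ are open with probability at least $(e_k/M)^M$.
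\eop

We now choose constants, which depend on $\rho$ only, in the following order.
\begin{itemize}
\item $\kappa:=\rho^{-i}$, $\ t:=\kappa^2/(24\rho)$ and $\alpha:=\kappa/(12\rho)$.
\item $i'$ is a positive integer with $2^{-i'}\le t/12$, and $\Lambda:=3\rho^{i+1+i'}$.
\item $j$ is an integer with $\sigma:=(\Lambda+2)2^{-j}\le\kappa/12$, and $\tau:=\rho^{-j}$. Note that $j>i+i'+1$.
\item $\beta\in(0,1)$ satisfies $\pi(\rho+1)\beta^2/\alpha\le\tau\sin\beta$, and $s_0:=\frac14\tau\sin\beta$.
\item $\eps:=\min\{s_0,t\}/30$ and $\eps_1:=\eps\rho^{-i'}$.
\item $k_0$ is an integer with $2^{-k_0}\le\eps_1/2$.
\item $N$ bounds the size of any family of compact subsets of $B(\rho^{i+1})$ no two of which are $\eps_1/2$-close. It is finite by the Arzel\`a--Ascoli theorem.
\end{itemize}

\begin{defi}
Let $m>k_0$, $\Delta:=E_m$ and $k\ge m-1$.
We say that $\Delta$ is $p$-visible at level $k$ if there is a non-empty compact set $K\subset\Lambda E_k$ with the following property.
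For every $y\in E_k$, with probability at least $p$, some open path $\gamma$ meets $\Delta$ and satisfies $|h_\gamma-h_{K+y}|\le\eps h_{E_k}$.
\end{defi}

The set $\Delta$ is $1$-visible at level $m-1$: take $K=\{0\}$ and let $\gamma$ be a vertex nearest to $y$.
The following lemma carries out the three steps described above.

\begin{lem}[Propagation lemma]\label{prop}
Let $\Delta=E_m$ be $p$-visible at level $k$, where $p>0$. Put $l:=k+j$ and assume that
$$x:=\frac{b_l^{1/N}}{p^2}<\frac{\min\{e_{l-i},e_{l+i}\}}{2N}\,.$$
Let $p':=e_{l+i}/N-2x$. Then $b_m\le x$, $\ a_m\ge p'$, and $\Delta$ is $p'$-visible at level $l-i'$.
\end{lem}

\pf
The notions in the statement are invariant under linear maps, so we choose coordinates in which $E_l=B(1)$. Then
$$B(\rho^{-r})\subset E_{l-r}\subset B(2^{-r})\qquad\text{and}\qquad B(2^r)\subset E_{l+r}\subset B(\rho^r)\,.$$
Edges have length at most $2^{-l}\le\eps_1/2$, and every point is within this distance of a lattice vector.
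Let $K$ be as in the definition of visibility.
We have $B(\tau)\subset E_k$ and $K+E_k\subset B(\sigma)$.
Moreover, $\rho\Delta\subset\rho E_{k+1}$ has diameter at most $\sigma$.

Let $O(A)$ be the event that some open path is $\eps_1$-close to $A$.
Define $D(A)$ in the same way for dual paths, and let $D^\Delta(A)$ be the event that such a dual path can be chosen to meet $\Delta$.

Consider a non-empty family $\mathcal G$ of paths in $B(\rho^{i+1})$, all in the same one of the two lattices.
It has at most $N$ members such that every member is $\eps_1/2$-close to one of them.
We draw two conclusions, using translation invariance to pass from $A$ to $A+y$.
\begin{itemize}
\item[(O)] If with probability at least $e$ some member of $\mathcal G$ is open, then there is $A\in\mathcal G$ with $\pr(O(A+y))\ge e/N$ for all $y\in\R^2$. This is a union bound.
\item[(D)] If with probability at least $1-b$ some member of $\mathcal G$ is a dual path, then there is $A\in\mathcal G$ with $\pr(D(A+y)^c)\le b^{1/N}$ for all $y\in\R^2$. This follows from positive association, applied to the at most $N$ increasing events that no dual path is $\eps_1/2$-close to a chosen member.
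\end{itemize}

\medskip\noindent\emph{First step: a wide dual shape.}
With probability at least $1-b_l$, the disc $B(\rho+1)$ contains a dual path of diameter at least $4$.
By (D), there is a set $A^*\subset B(\rho+1)$ of diameter at least $4$ such that
\begin{equation}\label{dual}
\pr\big(D(A^*+y)^c\big)\le b_l^{1/N}\qquad\text{for all }y\in\R^2\,.
\end{equation}
We claim that
\begin{equation}\label{wide}
w_{A^*}(u)\ge\kappa\qquad\text{for all unit vectors }u\,.
\end{equation}
Suppose that $w_{A^*}(u)<\kappa$.
The definition of $e_{l-i}$ and (O) give a set $A\subset\rho E_{l-i}\subset B(1/4)$ with $w_A(u)\ge2\kappa$ and $\pr(O(A+y))\ge e_{l-i}/N$ for all $y$.
In the direction $u'$ of a diameter of $A^*$ we have $w_A(u')\le1/2\le w_{A^*}(u')-\kappa$.
By Lemma \ref{gate}b), some translate $A+y$ interlaces $A^*$ with margin $\kappa/2>2\eps_1$.
So $O(A+y)$ and $D(A^*)$ are disjoint by Lemma \ref{gate}a).
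Hence $e_{l-i}/N\le b_l^{1/N}\le x$, contrary to our assumption.

\medskip\noindent\emph{Second step: dual paths through $\Delta$.}
We regard functions on the unit circle as functions of the angle $\theta$ of $u_\theta=(\cos\theta,\sin\theta)$, and put
$$Tf(\theta):=f(\theta+\beta)+f(\theta-\beta)-2\cos\beta\,f(\theta)\,.$$
Since $u_{\theta+\beta}+u_{\theta-\beta}=2\cos\beta\,u_\theta$, the operator $T$ annihilates linear functions and is non-negative on support functions. Furthermore,
$$\int_0^{2\pi}Th_{A^*}\,d\theta=2(1-\cos\beta)\int_0^{2\pi}h_{A^*}\,d\theta\le2\pi(\rho+1)\beta^2\,.$$
By the choice of $\beta$, every interval of length $2\alpha$ therefore contains an angle $\theta$ with
\begin{equation}\label{corner}
Th_{A^*}(\theta)+Th_{A^*}(\theta+\pi)\le\tau\sin\beta\,.
\end{equation}
In words, the hull of $A^*$ has no long flat side with normal $\pm u_\theta$.
Fix such an angle, let $v:=u_{\theta+\pi/2}$, and put
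$$Q:=(K+\tau v)\cup(K-\tau v)\subset B(\sigma)\,.$$
The hull of $Q$ does have such flat sides. Indeed, $h_Q(u)=h_K(u)+\tau|v\cdot u|$, so that $2\tau\sin\beta\le Th_Q(\theta)\le4\sigma$.
With $f:=h_Q-h_{A^*}$, it follows from \eqref{corner} that
$$s:=\frac{Tf(\theta)}{2+2\cos\beta}\in[s_0,2\sigma]\,.$$
Choose $y\in\R^2$ such that $f_y:=h_Q-h_{A^*+y}$ equals $s$ at both $\theta+\beta$ and $\theta-\beta$.
Since $Tf_y=Tf$, we get $f_y(\theta)=-s$. By \eqref{wide},
$$f_y(\theta+\pi)=w_Q(\theta)-w_{A^*}(\theta)+s\le4\sigma-\kappa\le-s\,.$$
Thus $A^*+y$ interlaces $Q$ with margin $s_0$. In particular their hulls meet, so $|y|\le\rho+2$.

For each sign, with probability at least $p$, some open path meets $\Delta$ and is $\eps$-close to $K\pm\tau v$.
If both paths exist, their union is $\eps$-close to $Q$.
As $\eps+\eps_1<s_0$, Lemma \ref{gate}c) then shows that every dual path which is $\eps_1$-close to $A^*+y$ meets $\Delta$.
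So these two events, together with $D^\Delta(A^*+y)^c$, imply $D(A^*+y)^c$.
All three events are increasing, and \eqref{dual} yields
\begin{equation}\label{rooted}
\pr\big(D^\Delta(A^*+y)^c\big)\le b_l^{1/N}/p^2=x\,.
\end{equation}
A dual path as in $D^\Delta(A^*+y)$ is too large to stay in $\rho\Delta$. This proves $b_m\le x$.

The same construction at the angle $\theta+\pi$ gives a second point $y'\in B(\rho+2)$ satisfying \eqref{rooted}.
We have $h_{A^*+y}(\theta)=h_Q(\theta)+s\le3\sigma$, and likewise $h_{A^*+y'}(\theta+\pi)\le3\sigma$.
Adding these inequalities and using \eqref{wide}, we obtain
\begin{equation}\label{apart}
(y'-y)\cdot u_\theta\ge\kappa-6\sigma\ge\kappa/2\,,\qquad|y'-y|\le3\rho\,.
\end{equation}

\medskip\noindent\emph{Third step: open paths through $\Delta$.}
We use the second step twice.
A first application gives points $y_1,y_1'$, whose difference $v_1:=y_1'-y_1$ has length at least $\kappa/2$.
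Let $u_2$ be a unit vector orthogonal to $v_1$.
A second application, with $\theta$ within $\alpha$ of the angle of $u_2$, gives points $y_2,y_2'$ with difference $v_2$.
By \eqref{apart},
$$|v_2\cdot u_2|\ge\kappa/2-3\rho\alpha=\kappa/4\ge t\,.$$
Hence $|\det(v_1,v_2)|\ge\kappa^2/8$, and a unit vector $u_1$ orthogonal to $v_2$ satisfies $|v_1\cdot u_1|\ge\kappa^2/(24\rho)=t$.

For $r=1,2$ put $W_r:=w_{A^*}(u_r)$ and $Q_r:=(A^*+y_r)\cup(A^*+y_r')\subset B(2\rho+3)$.
Since $w_{Q_r}(u)=w_{A^*}(u)+|v_r\cdot u|$,
\begin{equation}\label{cross}
w_{Q_1}(u_1)\ge W_1+t,\quad w_{Q_1}(u_2)=W_2,\qquad w_{Q_2}(u_1)=W_1,\quad w_{Q_2}(u_2)\ge W_2+t\,.
\end{equation}
With probability at least $e_{l+i}$, the disc $B(\rho^{i+1})$ contains an open path whose width in direction $u_1$ is at least $2^{i+1}\ge8\rho>W_1+t$.
Let $\gamma$ be its shortest initial piece with $w_\gamma(u_r)\ge W_r+t/3$ for at least one $r$.
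Edges are shorter than $t/3$, so $w_\gamma(u_r)\le W_r+2t/3$ for both $r$.
By (O), there is a set $A\subset B(\rho^{i+1})$ with these two properties such that $\pr(O(A+y))\ge e_{l+i}/N$ for all $y$.

By \eqref{cross}, there is an index $r$ such that $A$ is wider than $Q_r$ by at least $t/3$ in one of the directions $u_1,u_2$, and narrower by at least $t/3$ in the other.
So some translate $K'$ of $A$ interlaces $Q_r$ with margin $t/6$.
Their hulls meet, whence $K'\subset B(3\rho^{i+1})\subset\Lambda E_{l-i'}$.

Now let $y\in E_{l-i'}\subset B(t/12)$. Then $K'+y$ interlaces $Q_r$ with margin $t/12>2\eps_1$.
By \eqref{rooted}, the event
$$O(K'+y)\cap D^\Delta(A^*+y_r)\cap D^\Delta(A^*+y_r')$$
has probability at least $e_{l+i}/N-2x=p'$.
On this event, Lemma \ref{gate}c) forces the open path to meet $\Delta$.
Since $\eps_1\le\eps h_{E_{l-i'}}$ on the unit circle, $\Delta$ is $p'$-visible at level $l-i'$.
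Finally, the open path has diameter at least $\kappa>\sigma$, so it leaves $\rho\Delta$. Hence $a_m\ge p'$.
\eop

The old bound $p$ enters $p'$ only through the error term $x$. This is what makes the following iteration possible.

\medskip\noindent{\bf Proof of Theorem \ref{gauge}: }
Let $\delta\in(0,1]$. It suffices to bound $c_n$ from below in terms of $\rho,\varphi,\delta$ whenever $a_n\ge\delta$.
Put $k_1:=k_0+1$, and let $M$ be the constant of Lemma \ref{levels} for $J=4j+k_1$. Define
$$\xi:=\min\Big\{\frac\delta M,\frac{\varphi(\delta/M)}{2N}\Big\}\,,\qquad p:=\frac{\varphi(\xi)}{2N}\,.$$
Choose $\eta>0$, and then $\eta'\in(0,\eta]$, such that
$$\frac{\eta^{1/N}}{p^2}\le\frac p2\,,\qquad\eta<\Big(\frac{\varphi(\xi)}M\Big)^M,\qquad\frac{(\eta')^{1/N}}{p^2}\le\eta\,.$$
We claim that $c_n\ge(\eta')^M$.
For $n\le k_1+i$ this follows from Lemma \ref{levels}b).
So let $n>k_1+i$ and assume that $c_n<(\eta')^M$.

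Call a level $k$ undecided if $a_k\ge\xi$ and $b_k\le\eta$.
By Lemma \ref{levels}a),
\begin{equation}\label{top}
a_k\ge\delta/M\quad\text{and}\quad b_k\le\eta'\qquad\text{for all levels }k\in[n-4j,n-i]\,,
\end{equation}
so these levels are undecided.
We show by downward induction that all levels $m\in[k_1,n-i]$ are undecided.

Let $k_1\le m<n-4j$, and suppose that all levels in $(m,n-i]$ are undecided.
At these levels $e_k\ge\varphi(\xi)=2Np$.
The set $\Delta=E_m$ is $p$-visible at level $m-1$.
We apply Lemma \ref{prop} successively for
$$k=m-1,\quad m-1+(j-i'),\quad m-1+2(j-i'),\quad\dots$$
as long as $l+i\le n-i$, where $l=k+j$.
The first value of $k$ qualifies, and the levels $l-i$, $l$, $l+i$ always lie in $(m,n-i]$.
Each time, $x\le p/2$, so the lemma applies and gives $p'\ge2p-p=p$.
Thus $\Delta$ is again $p$-visible at the next value of $k$.

In the last application $l>n-3j$, so \eqref{top} holds at the levels $l$ and $l+i$. It gives
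$$b_m\le\frac{(\eta')^{1/N}}{p^2}\le\eta\,,\qquad a_m\ge\frac{\varphi(\delta/M)}N-p\ge\frac{\varphi(\delta/M)}{2N}\ge\xi\,.$$
So $m$ is undecided, which completes the induction.

In particular $k_1$ is undecided.
But then Lemma \ref{levels}b) yields $b_{k_1}\ge c_{k_1}\ge(\varphi(\xi)/M)^M>\eta$, a contradiction.
\eop

It remains to translate between rectangles and discs.

\medskip\noindent{\bf Proof of Theorem \ref{box}: }
Take $E_k:=B(2^k)$ and $\rho:=\max\{5,\lambda+2\}$.
Considering centred rectangles of size $2^{k+1}\times\lambda2^{k+1}$, we see from iii) that $\liminf e_k>0$.
In particular, edges of both directions are open with positive probability, so $e_k\ge c_k>0$ for every $k$.
Hence $\inf_ke_k>0$, and $\inf_ka_k>0$ by Lemma \ref{levels}a).
Theorem \ref{gauge}, with $\varphi$ constant on $(0,1]$, gives $b:=\inf_kb_k\ge\inf_kc_k>0$.

Let $R$ be a rectangle with side lengths $\lambda'n$ and $n$, where $n$ is large, and let $k$ be maximal with $2\rho\,2^k<n-2$.
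If $R$ is not crossed the long way, then some curve in $R$ crosses it the short way and avoids all open edges.
The faces it visits yield a dual path of diameter at least $n-2$ within distance $1$ of $R$.
This neighbourhood of $R$ is covered by at most $C=C(\rho,\lambda')$ lattice translates $z+E_k$.
The dual path joins one of them to the complement of $z+\rho E_k$.
By positive association, $R$ is therefore crossed the long way with probability at least $b^C$.
\eop

\section{A single scale is not enough}

The measure in Theorem \ref{counter} consists of vertical lanes which are alternately open and closed.
Rare, thin fingers drag many neighbouring lanes to the left without cutting them.
The open lanes become wide in every direction, while the closed lanes still block all long horizontal crossings.
The difficulty is to keep positive association, because the configuration is not a monotone function of the fingers.

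Fix integers $L\ge g\ge2$ and a number $\mu\in(0,1]$, and put $q:=\mu/100$.
Let $(\chi_t)_{t\in\Z}$ be the stationary Markov chain on $\{0,1\}$ which changes its state with probability $q$ in each step.
Independently, attach to each $(b,r)\in\Z^2$, called a finger, an independent length $\ell(b,r)$ with $\pr(\ell\ge k)=e^{-\mu k}$ for $k=0,1,2,\dots$.

\begin{defi}
The label of the vertex $(x,y)$ is
$$\Pi(x,y):=\max\Big\{x,\ \max_{(b,r)}\min\big\{b+\ell(b,r),\ 2x-b,\ b+L-g|y-r|\big\}\Big\}\,.$$
The colour of a vertex $v$ is $\chi_{\Pi(v)}$. An edge is open if both its endpoints have colour $1$.
\end{defi}

The law of the colouring is translation-invariant.
The following properties can be read off from the formula.
\begin{itemize}
\item[(L1)] $x\le\Pi(x,y)\le x+L/2$.
\item[(L2)] The finger $(b,r)$ can raise $\Pi(x,y)$ above $x$ only if $x-L<b<x$ and $|y-r|<L/g$, and then by at most $\ell(b,r)/2$.
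\item[(L3)] The labels of two vertices at distance $1$ or $\sqrt2$ differ by at most $g$.
\end{itemize}

We reveal the lanes from left to right.
The colour of each new label creates a positive covariance, and the fingers may create a negative one.
The fingers are forgotten much faster than the colours, and for this reason the positive part wins.

\begin{lem}[Association lemma]\label{assoc}
The colouring is positively associated.
\end{lem}

\pf
Let $f$ and $f'$ be increasing functions of the colours in a finite set $W$.
It suffices to show that their covariance is non-negative.
By (L2), only finitely many fingers affect $W$, and we discard the others.
Call $(b,r)$ alive at time $t$ if $b\le t\le b+\ell(b,r)$, and let $S_t$ be the set of fingers alive at time $t$.
Then $(S_t)$ is a Markov chain with independent coordinates.
The set $W_t:=\{v\in W:\Pi(v)\ge t\}$ is a function of $S_t$, because $x<t\le2x-b$ forces $b<t$.

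Start at a time $t_0$ that is smaller than the first coordinates of all these fingers and of all vertices of $W$.
Let $\mathcal F_t$ be generated by $\chi_s$ for $t_0\le s<t$ and by $S_s$ for $s\le t$.
Then $\mathcal F_{t_0}$ is trivial, and $\mathcal F_t$ determines the colours in $W\setminus W_t$, which is all of $W$ for large $t$.
So it is enough to prove that $\E(f|\mathcal F_{t+1})$ and $\E(f'|\mathcal F_{t+1})$ have non-negative covariance given $\mathcal F_t$.
From now on we fix $t$ and condition on $\mathcal F_t$. We write $\sd$ for the conditional standard deviation.

For $c\in\{0,1\}$ define
\begin{align*}
\Phi^c&:=\E(f\mid\chi_t=c,\ S_{t+1})\,,\\
F_s^c&:=\E(f\mid\chi_t=\dots=\chi_s=c,\ S_s)&&(s\ge t)\,,\\
G_s^c&:=\E(f\mid\chi_t=\dots=\chi_{s-1}=c,\ \chi_s=1-c,\ S_s)&&(s>t)\,,
\end{align*}
and put $D_s:=\E(F_s^1-F_s^0)$ and $D:=D_t=\E(\Phi^1-\Phi^0)$.
Define $\Phi'^c$ and $D'$ in the same way for $f'$.
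We will show that $D\ge0$ and
\begin{equation}\label{goal}
\sd\Phi^c\le0.7\sqrt q\,D\,.
\end{equation}
This suffices. Indeed, $\E(f|\mathcal F_{t+1})=\Phi^{\chi_t}$, and $\chi_t$ is independent of $S_{t+1}$ and has variance at least $q(1-q)$.
So the covariance in question is at least
$$q(1-q)DD'-\max_c\,\sd\Phi^c\,\sd\Phi'^c\ \ge\ q(0.99-0.49)DD'\ \ge\ 0\,.$$

\medskip\noindent\emph{The colours.}
Couple two copies of the chain $\chi$ as follows. In each step, with probability $1-2q$ both keep their states, and otherwise both take the value of the same fair coin.
This coupling preserves the order, whence
\begin{equation}\label{sandwich}
F_s^0\le G_s^c\le F_s^1\,.
\end{equation}
If the copies start from $1$ and $0$ at time $t$, then with probability $(1-2q)^{s-t}$ no coin is used up to time $s$.
Thus $D\ge(1-2q)^{s-t}D_s$, and so
\begin{equation}\label{growth}
0\le D_s\le e^{\mu(s-t)/8}D\,.
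\end{equation}

\noindent\emph{The fingers.}
Let $s>t$ and $k\ge0$. For every function $\Psi$ of $S_{s+k}$,
$$\sd\E(\Psi|S_s)\le R(s,k)\,\sd\Psi\,.$$
Here $R(s,k)$ is the largest correlation coefficient, over all fingers, between the indicators of being alive at times $s$ and $s+k$; it is taken to be $0$ for constant indicators.
This is the tensorization of maximal correlation \cite{W}, and it follows by expanding $\Psi$ in products of the normalized indicators.
If both indicators are non-constant, their means are $e^{-\mu a}$ and $e^{-\mu(a+k)}$ for some integer $a$ with $1\le a\le s-t$. Their squared correlation is then
$$e^{-\mu k}\,\frac{1-e^{-\mu a}}{1-e^{-\mu(a+k)}}\le e^{-\mu k}\,.$$
For $s=t+1$ we have $a=1$, and the left side equals $e^{-\mu k}/(1+e^{-\mu}+\dots+e^{-\mu k})$.
By the inequality between arithmetic and geometric means, this is at most $e^{-\mu k/2}/(k+1)$. Hence
\begin{equation}\label{contract}
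R(s,k)\le e^{-\mu k/2}\,,\qquad R(t+1,k-1)\le k^{-1/2}e^{-\mu(k-1)/4}\quad(k\ge1)\,.
\end{equation}

\noindent\emph{Comparison.}
Under the condition defining $G_s^c$, all vertices of $W_t\setminus W_s$ have colour $c$.
So $G_s^c$ does not change if we also condition on $S_{t+1},\dots,S_{s-1}$.
Decomposing according to the first change of colour, we obtain
$$F_s^c=\sum_{k\ge1}q(1-q)^{k-1}\E(G_{s+k}^c|S_s)\,,\qquad\Phi^c=\sum_{k\ge1}q(1-q)^{k-1}\E(G_{t+k}^c|S_{t+1})\,.$$
Let $V_s:=\max_c\sd G_s^c$. By \eqref{contract}, for $s>t$,
\begin{equation}\label{two}
\sd F_s^c\le q\sum_{k\ge1}e^{-\mu k/2}V_{s+k}\,,\qquad\sd\Phi^c\le q\sum_{k\ge1}k^{-1/2}e^{-\mu(k-1)/4}V_{t+k}\,.
\end{equation}
By \eqref{sandwich}, $G_s^c$ differs from $\frac12(F_s^1+F_s^0)$ by at most $\frac12(F_s^1-F_s^0)$.
Moreover, $\|F_s^1-F_s^0\|_2\le D_s+\sd F_s^1+\sd F_s^0$. Therefore
$$V_s\le\tfrac12D_s+\sd F_s^1+\sd F_s^0\,.$$
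The number $V:=\sup_{s>t}e^{-\mu(s-t)/8}V_s$ is finite because $f$ is bounded.
The last inequality, \eqref{growth} and \eqref{two} give
$$V\le\frac D2+2qV\sum_{k\ge1}e^{-3\mu k/8}\le\frac D2+\frac{16q}{3\mu}V\le\frac D2+\frac V2\,,$$
so $V\le D$. Inserting this into the second part of \eqref{two}, we arrive at
$$\sd\Phi^c\le qe^{\mu/4}D\sum_{k\ge1}k^{-1/2}e^{-\mu k/8}\le qe^{1/4}\sqrt{8\pi/\mu}\;D\le0.7\sqrt q\,D\,,$$
which is \eqref{goal}.
\eop

We can now choose the parameters.

\medskip\noindent{\bf Proof of Theorem \ref{counter}: }
Let $L$ be a large multiple of $30$, and put
$$n:=L/30\,,\qquad g:=\lceil L^{0.9}\rceil\,,\qquad\mu:=1.9\,(\log L)/L\,.$$
Then $qL\to\infty$ and $qg\to0$ as $L\to\infty$, and each of the following events has probability tending to one.
\begin{itemize}
\item[1)] Some finger $(b,r)$ with $0\le b\le L/10$ and $|r|\le L$ has length at least $L$. There are of order $L^2$ independent candidates, each successful with probability $L^{-1.9}$.
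\item[2)] No finger $(b,r)$ with $|b|\le2L$ and $r$ within $L/g$ of $\pm L$ has length at least $0.6L$. The expected number of such fingers is $O(L^{1.1-1.14})$.
\item[3)] $\chi$ equals $1$ on an interval $I_1\subset[0.9L,L)$ and equals $0$ on an interval $I_0\subset[L,2L)$, each consisting of $g$ integers. Indeed, with high probability the chain takes the required value in the first half of the given range, and then keeps it for $g$ steps.
\end{itemize}
Assume that all three events occur.
By (L1), labels are at most $L/2$ on $\{x\le0\}$ and at least $2L$ on $\{x\ge2L\}$.
Consider any sequence of vertices from the first of these sets to the second, with steps of length $1$ or $\sqrt2$.
By (L3), it contains a vertex with label in $I_0$ and a vertex with label in $I_1$.
The former has colour $0$, so no open path joins the two sets. This proves c).

The latter fact, together with duality for site percolation, shows that the rectangle $[0,2L]\times[-L,L]\subset B(3L)$ contains a path from bottom to top with all labels in $I_1$.
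This path is open.
By 2) and (L2), both its endpoints have first coordinate at least $0.9L-0.3L=0.6L$.
Let $(b,r)$ be the finger from 1), and let $(x,r)$ be a vertex of the path in row $r$.
Its label is less than $L$, whereas $b+\ell(b,r)\ge L$ and $b+L\ge L$.
Hence $2x-b<L$, and so $x\le0.55L$.
These three vertices span a triangle of area at least $L^2/20$ and diameter at most $3L$.
Its width in every direction is at least twice the area divided by the diameter, hence at least $L/30=n$. This proves b).

The edge configuration is an increasing function of the colouring, so it is positively associated by Lemma \ref{assoc}.
To obtain bounded energy, we independently declare each edge open with a small probability $\zeta$, declare it closed with probability $\zeta$, and leave it unchanged otherwise.
The result is an increasing function of the colouring and of independent three-valued variables, so it is still positively associated.
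For sufficiently small $\zeta$, with probability close to one no edge of $B(90n)$ is affected, and b) and c) persist.
\eop

\end{document}
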